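# A linear bound for the Fitting height in terms of a Carter subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dade's 1969 conjecture that the Fitting height of a finite soluble group is at most a constant times the composition length of a Carter subgroup. We also prove a non-coprime Hartley–Isaacs theorem for nilpotent groups of automorphisms, which confirms a conjecture of Khukhro.

## 1. Introduction

Groups are finite except in Corollary D. We write $h(G)$ for the Fitting height of $G$ and $F_i(G)$ for the terms of its upper Fitting series. We write $\ell(A)$ for the number of prime factors of $|A|$, counted with multiplicity. A *Carter subgroup* is a self-normalizing nilpotent subgroup.

### Previous results

Dade [4] proved Thompson's conjecture that the Fitting height of a soluble group $G$ is bounded in terms of the length of a Carter subgroup $C$. His bound is
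$$h(G)\le 10\,(2^{\ell(C)}-1)-4\ell(C).$$
He conjectured that a linear bound holds [4, (0.2)].

An important special case is that of a nilpotent group $A$ acting on a soluble group $G$ with $C_G(A)=1$.

- For coprime actions, Turull [14] proved $h(G)\le 2\ell(A)$.
- For cyclic $A$, Jabara [10] proved $h(G)\le 7\ell(A)^2$ without assuming coprimality.
- Ercan and Güloğlu obtained linear bounds under additional hypotheses. Their recent paper [5] records Dade's exponential bound as the only general one.

Nilpotency of $A$ cannot be dropped, by examples of Bell and Hartley [2].

Now allow $C_G(A)$ to be small rather than trivial. For coprime actions of soluble groups, Hartley and Isaacs [7] found a subgroup of bounded index whose Fitting height is linear in $\ell(A)$. Mazurov and Khukhro [13] proved an analogue for $C_G(A)$ of bounded rank, with Fitting height exponential in $\ell(A)$.

For an arbitrary automorphism of order $n$ with $m$ fixed points, Khukhro [11] found a soluble subgroup whose index and Fitting height are bounded in terms of $m$ and $n$. This solved Hartley's Problem 13.8(a) in the Kourovka Notebook. Khukhro conjectured that the Fitting height can be made to depend only on $n$, or even only on its number of prime factors. This was known when $n$ is a prime power (Hartley and Turau [8]).

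### New results

There is an absolute constant $c\in\mathbb N$ for which the following statements hold.

**Theorem A.** *If $C$ is a Carter subgroup of a soluble group $G$, then $h(G)\le c\,\ell(C)$. In particular, if a nilpotent group $A$ acts on a soluble group $G$ with $C_G(A)=1$, then $h(G)\le c\,\ell(A)$.*

Let $\operatorname{rk}(G)$ be the largest dimension of an elementary abelian section of $G$. It is at most the Prüfer rank of $G$.

**Theorem B.** *Let a nilpotent group $A\neq1$ act on a soluble group $G$. Then $|G:F_{c\ell(A)}(G)|$ is bounded in terms of $|A|$ and $\operatorname{rk}C_G(A)$.*

**Corollary C** (Khukhro's conjecture). *If a finite group $G$ has an automorphism $\varphi$ of order $n>1$ with $m$ fixed points, then $|G:F_{c\ell(\langle\varphi\rangle)}(G)|$ is bounded in terms of $m$ and $n$.*

**Corollary D.** *Let $G$ be a periodic locally soluble group. Suppose that $G$ has a finite nilpotent subgroup $A\ne1$ whose centralizer has finite Prüfer rank, for example a Chernikov centralizer. Then a normal subgroup of finite index in $G$ has a normal series of length at most $c\,\ell(A)$ with locally nilpotent factors.*

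The constant $c$ is effective but large. We do not prove the sharper conjecture $h(G)\le\ell(A)$ for fixed-point-free actions. Only Corollary C uses the classification of finite simple groups.

### Method

Our argument has a loose parallel in Magaard and Waldecker's study [12] of transitive groups whose non-identity elements fix at most three points. There, scarcity of fixed points and orbit counting pin down the point stabilizers in a Sylow subgroup, and information about stabilizers is passed from one prime to the next [12, §2].

We work with a bound on the *proportion* of fixed points in place of a bound on their number (Lemmas 3.3 and 4.1), and we pass information along the Fitting series. The new ingredient is to consider all transitive actions at once, measuring each by the mean of $2^{\ell(A_\alpha)}$ over its points $\alpha$. We show that the maximum of this mean decays geometrically down the Fitting series, except where $A$ has many fixed points on a chief factor. The mean lies between $1$ and $2^{\ell(A)}$, so a linear bound follows.

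The class-two sections of §3 are a standard device going back to Hall–Higman and Dade. The character estimate (5.5) is also classical.

Besides basic Clifford theory, coprime action and character theory [9], we use the following results.

- **(Z)** The derived length of a soluble linear group is bounded in terms of its degree (Zassenhaus; see [15, Ch. 3]).
- **(C)** The image of a Carter subgroup in a quotient of a soluble group is a Carter subgroup [3].
- **(M)** A completely reducible soluble subgroup of $\mathrm{GL}_d(p)$ has an abelian normal subgroup of index bounded in terms of $d$ (Mal'cev; see [15, Ch. 3]).
- **(R)** A $p$-group of automorphisms of an abelian $p$-group of rank $r$ has rank bounded in terms of $r$ (Gorchakov, Hall, Merzlyakov; see [1, Lemma 2.9]).

Theorem A needs only (Z) and (C).

## 2. The main technical theorem

In §§2–6, $\Gamma$ is a soluble group, $G$ is a normal subgroup of $\Gamma$, and $A$ is a nilpotent subgroup of $\Gamma$. Write $A=A_p\times A_{p'}$ for each prime $p$.

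Put $h=h(G)$, $N_0=G$ and $N_{i+1}=\gamma_\infty(N_i)$. Then $N_i\trianglelefteq\Gamma$, each $N_i/N_{i+1}$ is nilpotent, and $[N_{i+1},N_i]=N_{i+1}$. Moreover $h$ is the least integer with $N_h=1$.

Let $V$ be an irreducible $\mathbb F_p\Gamma$-module.

- $V$ has **depth** $d\ge1$ if $N_d$ acts trivially on $V$ and $N_{d-1}$ does not. By Clifford's theorem, $V$ then has no trivial $N_{d-1}$-composition factor.
- $V$ is **rich** if $\dim C_V(A_{p'})\ge \dim V/(4|A|^2)$.

Both properties pass to the dual module.

Call an integer $m$ with $1\le m<h$ *rich* if $\Gamma$ has a rich chief factor $X/Y$ of depth $m$ with $N_{m+1}\le Y<X\le N_m$.

**Theorem 2.1.** *There is an absolute constant $c_0\in\mathbb N$ such that $h(G)\le c_0(\ell(A)+b+1)$, where $b$ is the number of rich integers.*

## 3. Layers and test sets

A **layer of depth $d$** is a chain $Y\le Z<X$ of normal subgroups of $\Gamma$ such that:

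- $X/Z$ is a chief factor of depth $d$;
- $[Z,X]\le Y$, and $N_{d-1}$ acts nilpotently on $Z/Y$;
- $[X,N_{d-1}]Y=X$.

In particular $X/Y$ is nilpotent of class at most $2$. Every chief factor $X/Y$ of depth $d$ gives a layer with $Z=Y$.

**Lemma 3.1.** *Let $V$ be an irreducible $\mathbb F_p\Gamma$-module of depth $d+1\ge2$, and let $Y=C_\Gamma(V)$. There is a layer $Y\le Z<X$ of depth $d$ such that $X\le N_dY$, the group $P=X/Y$ is a $p'$-group, and $C_V(P)=0$.*

*Proof.* Passing to $\Gamma/Y$, assume $Y=1$. Then $N_d$ is non-trivial and nilpotent. It is a $p'$-group because $O_p(\Gamma)=1$.

Put $L=N_{d-1}$. Choose $X$ minimal among the non-trivial normal subgroups of $\Gamma$ that lie in $N_d$ and satisfy $[X,L]=X$. The group $N_d$ is one such subgroup.

If $T<X$ is normal in $\Gamma$, then the series $T\ge[T,L]\ge[T,L,L]\ge\cdots$ reaches $1$, by minimality of $X$. So $T$ lies in $Z:=X\cap Z_\infty(L)$. Also $Z<X$, since $[X,L]=X$. Hence $X/Z$ is a chief factor.

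This factor is centralized by the nilpotent normal subgroup $N_d$, but not by $L$. The hypercentre $Z_\infty(L)$ centralizes $\gamma_\infty(L)=N_d$, so $[Z,X]=1$. Finally, $C_V(X)$ is a proper submodule of $V$, hence zero. ∎

In the situation of Lemma 3.1, we identify irreducible $\overline{\mathbb F}_pP$-modules with ordinary irreducible characters $\psi$ of $P$. Let $Z(\psi)$ be the subgroup acting by scalars, and put
$$P_\psi=P/Z(\psi).$$
This is a quotient of $X/Z$, and $|P_\psi|=\psi(1)^2$ by [9, Theorem 2.31]. We note:

**(3.1)** *If $\psi\neq1$ is $N_{d-1}$-invariant, then $P_\psi\ne1$, and $N_{d-1}$ fixes no non-identity element of $P_\psi$.*

Indeed, an invariant linear character is trivial on $[P,N_{d-1}]=P$, and $X/Z$ has no trivial $N_{d-1}$-composition factor.

If a group acts on a finite set $\Delta$ with an invariant probability measure, we write $\operatorname{mov}(x)$ for the measure of the set of points moved by $x$.

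**Lemma 3.2** (test sets). *Let $V$ be an irreducible $\mathbb F_p\Gamma$-module of depth $d\ge2$, and let $N_{d-2}\le M\le\Gamma$. Let $U\neq0$ be a quotient of the $\mathbb F_pM$-module $V$, of dimension $n$. There is an $M$-set $\Delta$ with an invariant probability measure such that:*

1. *$|\Delta|\le n^2$;*
2. *$C_M(U)$ acts trivially on $\Delta$, and $N_{d-2}$ fixes no point of $\Delta$;*
3. *$\dim[U,x]\ge \frac n4\operatorname{mov}(x)$ for all $x\in M$.*

*Proof.* Take $P$ from Lemma 3.1. Its layer has depth $d-1$. The group $P$ is a normal subgroup of the image of $M$ in $\mathrm{GL}(V)$, so it acts on $U$. Write $U\otimes\overline{\mathbb F}_p=\bigoplus U_\psi$ as the sum of its non-zero $P$-homogeneous components. Each $\psi$ that occurs is non-trivial.

Let $\Delta$ consist of:

- the pairs $(\psi,1)$, for the linear $\psi$ that occur;
- the pairs $(\psi,u)$ with $1\ne u\in P_\psi$, for the non-linear $\psi$ that occur.

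Spread the mass $(\dim U_\psi)/n$ uniformly over the points above $\psi$. The group $M$ acts on $\Delta$ by conjugation and preserves this measure.

We have $|\Delta|\le\sum\psi(1)^2\le n^2$. An element of $C_M(U)$ centralizes $P/C_P(U)$, so it acts trivially on $\Delta$. The rest of (2) follows from (3.1).

For (3), let $U'$ be the sum of the $U_\psi$ with $\psi^x\ne\psi$. Then $\dim[U',x]\ge\frac12\dim U'$.

Now suppose that $\psi^x=\psi$ and that $x$ moves a point above $\psi$. Then $z=[y,x]\notin Z(\psi)$ for some $y\in P$. Since $P$ has class at most $2$, some $P$-conjugate of $z$ acts on $U_\psi$ as $\zeta z$ for a scalar $\zeta\neq1$. Thus the fixed space of $z$ has the same dimension as another eigenspace, and $\dim[U_\psi,z]\ge\frac12\dim U_\psi$. As $z=(x^{-1})^yx$, we get $\dim[U_\psi,x]\ge\frac14\dim U_\psi$. Adding these contributions proves (3). ∎

**Lemma 3.3.** *Suppose a permutation group has a transitive normal subgroup $P$ of nilpotency class at most $2$. Then each of its non-identity elements moves at least a quarter of the points.*

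*Proof.* Let $y\in P$ fix a point $\alpha$. For $t\in P$, the element $y$ fixes $\alpha^t$ exactly when $[y,t^{-1}]\in P_\alpha$. These $t$ form a subgroup, because $t\mapsto[y,t^{-1}]$ is a homomorphism. So a non-identity element of $P$ fixes at most half of the points.

Suppose $x$ moves fewer than a quarter of the points. For each $y\in P$, the element $[y,x]\in P$ moves fewer than half of them, and is therefore trivial. So $x$ centralizes a transitive group and fixes a point. Hence $x=1$. ∎

## 4. Counting fixed points

Put $\omega(D)=2^{\ell(D)}$. If $D_1<D$, then
$$2\le \omega(D)/\omega(D_1)\le|D:D_1|.\tag{4.1}$$

We now fix three absolute constants $\varepsilon$, $n_0$ and $s$. Let $\varepsilon=1/2000$, and put $Q(n)=(n^2)^{\log_2(n^2/\varepsilon)}$. Choose $n_0$ such that
$$\frac{4Q(n)}{\varepsilon}\,2^{-\varepsilon n/16}\le\frac{\varepsilon}{n^2}\qquad\text{for all }n\ge n_0.\tag{4.2}$$
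In particular $n^22^{-n/16}\le\frac12$ for $n\ge n_0$. By (Z), choose an integer $s\ge3$ such that every soluble linear group of degree less than $n_0$ has derived length less than $s-1$.

The symbol $\mathbb E$ denotes an average.

**Lemma 4.1.** *Let $n\ge n_0$. Let a nilpotent group $B$ act on a set $\Omega$ with the uniform measure, and on a set $\Delta$ of size at most $n^2$ with an invariant probability measure. Suppose each $x\in B$ fixes a proportion at most $2^{-n\operatorname{mov}(x)/4}$ of $\Omega$, where $\operatorname{mov}$ refers to $\Delta$. Then, for independent $\alpha\in\Omega$ and $\delta\in\Delta$,*
$$(1-\varepsilon)\,\mathbb E_\alpha\,\omega(B_\alpha)\le\mathbb E_{\alpha,\delta}\,\omega(B_\alpha\cap B_\delta)+2\varepsilon\,\mathbb E_\delta\,\omega(B_\delta).$$

*Proof.* Put $\omega_0=\mathbb E_\delta\,\omega(B_\delta)$. By (4.1), $\omega(B)\le n^2\omega_0$. Divide the points $\alpha$ into three types:

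- **(i)** $B_\alpha$ fixes pointwise a subset of $\Delta$ of measure at least $1-\varepsilon$;
- **(ii)** $\alpha$ is not of type (i), and $\omega(B_\alpha)\le\varepsilon\omega_0$;
- **(iii)** all remaining points.

For type (i) we have $(1-\varepsilon)\omega(B_\alpha)\le\mathbb E_\delta\,\omega(B_\alpha\cap B_\delta)$. Type (ii) contributes at most $\varepsilon\omega_0$ to $\mathbb E_\alpha\,\omega(B_\alpha)$. It suffices to show that the proportion $\theta$ of points of type (iii) is at most $\varepsilon/n^2$, since these points then also contribute at most $\varepsilon\omega_0$.

Write $B=S\times S_1$, where $S$ is the Hall subgroup for the primes at most $n^2$. Then $S_1$ acts trivially on $\Delta$. Put
$$J=\{x\in S:\operatorname{mov}(x)\ge\varepsilon/4\}.$$

Let $\alpha$ have type (iii). Then $\omega(B)/\omega(B_\alpha)<n^2/\varepsilon$, so $|B:B_\alpha|$ has fewer than $\log_2(n^2/\varepsilon)$ prime factors. Hence $|S:S_\alpha|\le Q(n)$.

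Since $B_\alpha=S_\alpha\times(S_1)_\alpha$, the points of $\Delta$ not fixed by $S_\alpha$ have measure greater than $\varepsilon$. Each of them is moved by at least half of the elements of $S_\alpha$. So the mean of $\operatorname{mov}$ over $S_\alpha$ exceeds $\varepsilon/2$, and therefore
$$|J\cap S_\alpha|\ge\frac\varepsilon4|S_\alpha|\ge\frac{\varepsilon|S|}{4Q(n)}.$$

Count the pairs $(x,\alpha)$ in which $x\in J$ fixes $\alpha$. This gives
$$\theta\cdot\frac{\varepsilon|S|}{4Q(n)}\le|S|\,2^{-\varepsilon n/16}.$$
By (4.2), $\theta\le\varepsilon/n^2$. ∎

## 5. The decay estimate

For $H\le\Gamma$ define
$$w(H)=\mathbb E_{g\in\Gamma}\ \omega(A^g\cap H).$$
The function $w$ is monotone under inclusion and invariant under conjugation. It satisfies $1\le w(H)\le2^{\ell(A)}$.

If $G\not\le H$, the **level** of $H$ is the largest $i$ with $N_i\not\le H$. For $0\le i<h$, let $\tau_i$ be the maximum of $w(H)$ over subgroups of level $i$. Such subgroups exist, for example $N_{i+1}$. For $s\le m\le h$ put
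$$\sigma_m=\max(\tau_{m-s},\dots,\tau_{m-1}).$$

**Proposition 5.1.** *Let $s\le m<h$. Then $\tau_m\le2\sigma_m$. If $m$ is not rich, then $\tau_m\le(1-\varepsilon)\sigma_m$.*

For the rest of this section, fix such an $m$ and write $\sigma=\sigma_m$ and $N=N_{m-s}$. By definition,
$$w(M)\le\sigma\quad\text{whenever } N_m\le M\le\Gamma\text{ and }N\not\le M.\tag{5.1}$$

We shall use the following observation twice.

**(5.2)** *Let $N\le M\le\Gamma$. Let $U\ne0$ be an $M$-module quotient of an irreducible $\Gamma$-module of depth $d\in\{m-1,m\}$. Then $\dim U\ge n_0$. Moreover Lemma 3.2 applies, and its test set satisfies $w(M_\delta)\le\sigma$ for every $\delta\in\Delta$.*

Indeed, $N_{d-1}$ acts non-trivially on $U$, and $N_{d-1}\le N_{m-2}\le N^{(s-2)}$. So the image of $N$ in $\mathrm{GL}(U)$ has derived length at least $s-1$, which gives $\dim U\ge n_0$. Next, $d\ge2$ and $N_{d-2}\le N$, because $m\ge s\ge3$. By Lemma 3.2(2), each $M_\delta$ contains $N_m$ but not $N$. So (5.1) applies.

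The next lemma shows that if a point stabilizer has nearly maximal weight, then so does the kernel on a whole orbit of a layer.

**Lemma 5.2.** *Let $Y\le Z<X$ be a layer of depth $d\in\{m-1,m\}$. Let $Y\le H\le\Gamma$, put $M=HX$, and suppose $X\not\le H$ and $N_m\le M$. Let $K$ be the core of $H$ in $M$. Then $w(H)\le2\sigma$. If $w(H)\ge(1-\eta)\sigma$ with $\eta\geq0$, then*
$$w(K)\ge(1-8\eta-24\varepsilon)\sigma.$$

*Proof.* Both assertions follow from the inequality
$$(1-\varepsilon)w(H)\le\left(\tfrac78+2\varepsilon\right)\sigma+\tfrac18\min(w(K),\sigma),\tag{5.3}$$
which we now prove.

Let $\Omega$ be the set of right cosets of $H$ in $M$. The kernel of $M$ on $\Omega$ is $K$, the subgroup $X$ is transitive, and $Y$ acts trivially. For every $D\le M$,
$$\mathbb E_{\alpha\in\Omega}\,\omega(D_\alpha)\le\tfrac78\,\omega(D)+\tfrac18\,\omega(D\cap K).\tag{5.4}$$
This is an equality if $D\le K$. Otherwise Lemma 3.3 and (4.1) give $\omega(D_\alpha)\le\frac12\omega(D)$ for at least a quarter of the points.

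For $g\in\Gamma$ put $B(g)=A^g\cap M$. Every $M_\alpha$ is conjugate to $H$, so
$$w(H)=\mathbb E_g\mathbb E_\alpha\,\omega(B(g)_\alpha).$$

*Case 1: $N\not\le M$.* Then $w(K)\le w(M)\le\sigma$ by (5.1). Apply (5.4) with $D=B(g)$ and average over $g$ to obtain (5.3).

*Case 2: $N\le M$.* Put $U=X/(H\cap X)Z$. This is an $M$-module quotient of $X/Z$.

We claim that $U\neq0$. Otherwise $X=(H\cap X)Z$. Since $[Z,X]\le Y\le H$, the subgroup $H\cap X$ is then normal in $X$, and hence in $M$. The non-trivial group $X/(H\cap X)$ is $M$-isomorphic to a quotient of $Z/Y$, so $N_{d-1}$ acts nilpotently on it. This contradicts $[X,N_{d-1}]Y=X$.

Let $n=\dim U$, and take the test set $\Delta$ given by (5.2). Suppose $x\in M$ fixes both $\alpha$ and $\alpha^y$, where $y\in X$. Then $y^xy^{-1}\in X_\alpha\le(H\cap X)Z$, so $x$ fixes the image of $y$ in $U$. Hence the proportion of $\Omega$ fixed by $x$ is at most
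$$|U:C_U(x)|^{-1}\le2^{-n\operatorname{mov}(x)/4}.$$

So Lemma 4.1 applies to $B=B(g)$. Combining it with (5.4) for $D=B_\delta$ gives
$$(1-\varepsilon)\mathbb E_\alpha\,\omega(B_\alpha)\le\mathbb E_\delta\left[\left(\tfrac78+2\varepsilon\right)\omega(B_\delta)+\tfrac18\,\omega(B_\delta\cap K)\right].$$
Average over $g$. The mean of $\omega(B_\delta)$ is $w(M_\delta)\le\sigma$. The mean of $\omega(B_\delta\cap K)$ is $w(M_\delta\cap K)\le\min(w(K),\sigma)$. This proves (5.3). ∎

**Lemma 5.3.** *Let $V$ be an irreducible $\mathbb F_p\Gamma$-module of depth $m$. If $w(\Gamma_v)\ge(1-32\varepsilon)\sigma$ for some $0\neq v\in V$, then $V$ is rich.*

*Proof.* **Step 1: a heavy subgroup fixing a $P$-submodule pointwise.** Take the layer $Y\le Z<X$ of depth $m-1$ and the group $P=X/Y$ from Lemma 3.1. The subgroup $H=\Gamma_v$ contains $Y\ge N_m$ and does not contain $X$. By Lemma 5.2, the core $K$ of $H$ in $HX$ satisfies
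$$w(K)\ge(1-\eta)\sigma,\qquad\text{where }\eta=280\varepsilon<\tfrac16.$$
The group $K$ fixes every vector of the orbit $vX$.

Let $k$ be the field $\operatorname{End}_\Gamma(V)$, and put $\widetilde V=V\otimes_k\bar k$. This is an irreducible $\bar k\Gamma$-module, and
$$\frac{\dim C_{\widetilde V}(A_{p'})}{\dim\widetilde V}=\frac{\dim C_V(A_{p'})}{\dim V}.$$
For each irreducible $P$-constituent $\psi$ of $\widetilde V$, write:

- $V_\psi$ for its homogeneous component;
- $I_\psi$ for its inertia group in $\Gamma$;
- $K_\psi$ for the kernel of the action of $I_\psi$ on $P/\ker\psi$.

Choose an irreducible $P$-submodule $W$ of the $\bar k$-span of $vX$, with character $\chi\ne1$. Since $K$ fixes $W$ pointwise, $y$ and $y^x$ act identically on $W$ for all $y\in P$ and $x\in K$. Hence $K\le K_\chi$.

**Step 2: many constituents are good.** Call $\psi$ *good* if, with $B=A\cap I_\psi$ and $D=A\cap K_\psi$,
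$$\sum_{1\ne xD\in B/D}|P_\psi:C_{P_\psi}(x)|^{-1/2}\le\tfrac12.$$
The set of good characters is $A$-invariant. We claim that a proportion at least $1/(2|A|)$ of the elements $g\in\Gamma$ satisfy
$$A^g\cap K_\chi\le K\quad\text{and}\quad\chi^{g^{-1}}\text{ is good}.\tag{$*$}$$

Put $I=I_\chi$, and define an $I$-set $\Delta$ as follows.

- If $N\not\le I$, let $\Delta$ be a single point.
- If $N\le I$, then by (3.1) the group $P_\chi$ is a non-zero $I$-module quotient of $X/Z$. Let $n$ be its dimension, and let $\Delta$ be the test set from (5.2).

In both cases $K_\chi$ acts trivially on $\Delta$. By (5.1) and (5.2), $w(I_\delta)\le\sigma$ for all $\delta\in\Delta$.

Put $B(g)=A^g\cap I$ and $D(g)=A^g\cap K$. Let $\mathcal G$ be the set of $g$ for which $B(g)_\delta=D(g)$ on a set of $\delta$ of measure at least $\frac12$. Consider
$$\mathbb E_\delta\,\omega(B(g)_\delta)-\omega(D(g)).$$
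This quantity is non-negative, and its mean over $g$ is at most $\sigma-w(K)\le\eta\sigma$. By (4.1), it is at least $\frac12\omega(D(g))$ when $g\notin\mathcal G$. Therefore
$$\mathbb E_g\big[\omega(D(g))\,\mathbf 1_{\mathcal G}(g)\big]\ge w(K)-2\eta\sigma\ge(1-3\eta)\sigma\ge\tfrac12.$$
As $\omega(D(g))\le|A|$, the set $\mathcal G$ has density at least $1/(2|A|)$.

Let $g\in\mathcal G$. The group $A^g\cap K_\chi$ lies in every $B(g)_\delta$, so it equals $D(g)$. If $N\not\le I$, then $B(g)=D(g)$, and $\chi^{g^{-1}}$ is good because the sum is empty.

If $N\le I$, then $|B(g):D(g)|\le|\Delta|\le n^2$. Each $x\in B(g)\setminus D(g)$ has $\operatorname{mov}(x)\ge\frac12$, so $|P_\chi:C_{P_\chi}(x)|\ge2^{n/8}$ by Lemma 3.2(3). After conjugation by $g^{-1}$, the sum in the definition of goodness is thus at most $n^22^{-n/16}\le\frac12$. This proves the claim.

**Step 3: good constituents give fixed vectors.** Let $\psi$ be good, with $B$ and $D$ as in the definition, and put $T_\psi=C_{V_\psi}(D)$. The group $D$ is normal in $B$ and commutes with $P$ on $V_\psi$. So $T_\psi$ is invariant under both $P$ and $B$. Let $\phi$ be its Brauer character. For $x\in B_{p'}$ we have
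$$|\phi(x)|\le\phi(1)\,|P_\psi:C_{P_\psi}(x)|^{-1/2}.\tag{5.5}$$

To see this, regard $\phi$ as an ordinary character of the $p'$-group $P\rtimes\langle x\rangle$. The character $\psi$ has an extension $\hat\psi$ to this group, and each constituent of $\phi$ is $\hat\psi$ times a linear character [9, 11.22 and 6.17].

Now $|\hat\psi(x)|^2$ is the trace of conjugation by $x$ on the matrix algebra of degree $\psi(1)$. The images of a transversal for $Z(\psi)$ in $P$ span this algebra. There are $\psi(1)^2$ of them, so they form a basis. The element $x$ permutes this basis up to roots of unity. Hence $|\hat\psi(x)|^2\le|C_{P_\psi}(x)|$, which gives (5.5).

Average $\phi$ over $B_{p'}/D_{p'}$. By (5.5) and goodness,
$$\dim C_{T_\psi}(B_{p'})\ge\frac{\dim T_\psi}{2|B_{p'}|}.$$
Let $T$ be the direct sum of the $T_\psi$ over all good $\psi$. The group $A_{p'}$ permutes these $\psi$, with stabilizers $A_{p'}\cap I_\psi$. Applying Frobenius reciprocity to each orbit gives
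$$\dim C_T(A_{p'})\ge\frac{\dim T}{2|A_{p'}|}.$$

**Step 4: $T$ is large.** Fix $0\ne u\in W$. If $g$ satisfies $(*)$, then $ug^{-1}\in T$. Since $\widetilde V$ is irreducible, it has a basis contained in the orbit $u\Gamma$. Translate this basis by a uniformly random element of $\Gamma$. Each basis vector lands in $T$ with probability at least $1/(2|A|)$. Hence $\dim T\ge\dim\widetilde V/(2|A|)$.

With Step 3, this gives $\dim C_{\widetilde V}(A_{p'})\ge\dim\widetilde V/(4|A|^2)$. ∎

*Proof of Proposition 5.1.* Since $w$ is monotone, we may choose $H$ with $w(H)=\tau_m$ that is maximal among subgroups of level $m$.

We have $N_{m+1}\le H$, and $N_m/N_{m+1}$ is nilpotent. Therefore $(H\cap N_m)N_m'<N_m$. So $HN_m'$ also has level $m$, and hence $N_m'\le H$.

Let $Y$ be the largest normal subgroup of $\Gamma$ contained in $H\cap N_m$. Choose a chief factor $V=X/Y$ of $\Gamma$ with $X\le N_m$, of characteristic $p$ say. Then $X\not\le H$, so $N_m\le HX$ by maximality of $H$.

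We check that $V$ has depth $m$. The group $N_m/Y$ is abelian, so $N_m$ centralizes $V$. The nilpotent group $L=N_{m-1}/N_m$ acts on the Sylow $p$-subgroup $S$ of $N_m/Y$, and $[S,L]=S$. The $p$-group $L_p$ acts nilpotently on $S/[S,L_{p'}]$, so this quotient is trivial. By coprime action $C_S(L_{p'})=1$. Hence $N_{m-1}$ does not centralize $V$.

Apply Lemma 5.2 with $Z=Y$. It gives $\tau_m\le2\sigma$.

Suppose now that $\tau_m>(1-\varepsilon)\sigma$. Then the core $K$ of $H$ in $HX$ has $w(K)\ge(1-32\varepsilon)\sigma$. Since $[X,K]\le X\cap K\le X\cap H$, the group $K$ acts trivially on the non-zero quotient $X/(X\cap H)$ of $V$. So $K$ fixes a non-zero vector of $V^*$. By Lemma 5.3, $V^*$ is rich. Hence $V$ is rich, and so is $m$. ∎

## 6. Proofs of Theorem 2.1 and Theorem A

*Proof of Theorem 2.1.* We take $c_0=1401s$. Put $t=\lfloor h/s\rfloor$; we may assume $t\ge1$. Proposition 5.1 gives the following, whenever the indices are in range:

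- $\sigma_{m+1}\le2\sigma_m$;
- $\sigma_{m+1}\le\sigma_m$ if $m$ is not rich;
- $\sigma_{m+s}\le(1-\varepsilon)\sigma_m$ if none of $m,\dots,m+s-1$ is rich.

Divide $s,\dots,ts-1$ into $t-1$ blocks of $s$ consecutive integers. At least $t-1-b$ blocks contain no rich integer. Therefore
$$1\le\sigma_{ts}\le2^b(1-\varepsilon)^{t-1-b}\sigma_s\le2^{\ell(A)+b}(1-\varepsilon)^{t-1-b}.$$
Since $(\ln2)/\varepsilon<1400$, we obtain $t\le1+b+1400(\ell(A)+b)$. Thus $h<s(t+1)\le c_0(\ell(A)+b+1)$. ∎

From now on, put $c=5c_0$.

*Proof of Theorem A.* We may assume $G\ne1$, so that $\ell(C)\ge1$. Apply Theorem 2.1 with $\Gamma=G$ and $A=C$.

Let $m$ be rich, as witnessed by a chief factor $V=X/Y$ of characteristic $p$. The $p$-group $A_p$ acts on the non-zero space $C_V(A_{p'})$, so $C_V(A)\neq0$. By (C), the subgroup $CY/Y$ is self-normalizing in $G/Y$, so it contains $C_V(A)$. Hence $C\cap X\not\le Y$, and therefore $C\cap N_m>C\cap N_{m+1}$.

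This can happen for at most $\ell(C)$ values of $m$. So $b\le\ell(C)$, and
$$h(G)\le c_0(2\ell(C)+1)\le c\,\ell(C).$$

Finally, if a nilpotent group $A$ acts on $G$ with $C_G(A)=1$, then $A$ is a Carter subgroup of $G\rtimes A$. This gives the second assertion. ∎

## 7. Small centralizers

In this section a nilpotent group $A$ acts on a soluble group $G$, with $\operatorname{rk}C_G(A)\le r$. *Bounded* means bounded in terms of $|A|$ and $r$. The function $\operatorname{rk}$ is subadditive in extensions, and its value on a group is the maximum of its values on the Sylow subgroups.

**Lemma 7.1.** *If $G$ is a $p$-group, then $\operatorname{rk}C_G(A_{p'})$ is bounded.*

*Proof.* Replace $G$ by $C_G(A_{p'})$ and $A$ by $A_p$. Let $E$ be a maximal abelian normal subgroup of the $p$-group $GA$. The $\mathbb F_pA$-module $\Omega_1(E\cap G)$ has socle of dimension at most $r$, so it embeds in $(\mathbb F_pA)^r$. Thus $\operatorname{rk}E\le r|A|+\ell(A)$. Since $GA/E$ acts faithfully on $E$, the result follows from (R). ∎

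**Lemma 7.2.** *If $N$ is a nilpotent $A$-invariant normal subgroup of $G$, then $\operatorname{rk}C_{G/N}(A)$ is bounded.*

*Proof.* By coprime action, factoring out the Hall subgroup of $N$ for the primes not dividing $|A|$ does not increase the rank of the fixed-point subgroup. At most $\ell(A)$ primes remain. So it suffices to treat the case where $N$ is a $p$-group.

Then $C_G(A_{p'})$ covers $C_{G/N}(A_{p'})$. Passing to $C_G(A_{p'})$, we may assume that $A$ is a $p$-group. Passing to the preimage of $C_{G/N}(A)$, we may also assume $[G,A]\le N$. We now bound $\operatorname{rk}G$.

A Sylow $p$-subgroup of $G$ contains $N$, so it is $A$-invariant. It has bounded rank by Lemma 7.1. In particular the normal $p$-subgroup $NA$ of $GA$ has bounded rank $d$.

Let $S$ be a Sylow $q$-subgroup of $G$ with $q\ne p$. Then $C_S(NA)\le C_G(A)$. The quotient $S/C_S(NA)$ acts faithfully on the Frattini quotient of $NA$, so it embeds in $\mathrm{GL}_d(p)$. It is monomial over $\overline{\mathbb F}_p$, so it is an extension of an abelian group of rank at most $d$ by a subgroup of $\mathrm{Sym}(d)$. Hence $\operatorname{rk}S$ is bounded. ∎

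*Proof of Theorem B.* Put $k=c_0(\ell(A)+1)$ and $L=2k+1$. Then $L\le c\,\ell(A)$.

Let $R(G)$ be the intersection of the subgroups $C_G(V)$, where $V$ runs over the rich chief factors of $\Gamma=GA$ lying in $G$. An empty intersection is taken to be $G$. Apply Theorem 2.1 to the normal subgroup $R(G)$ of $\Gamma$. No integer is rich, because $R(G)$ would act non-trivially on a witnessing factor. Hence
$$h(R(G))\le k.\tag{7.1}$$

Suppose first that $h(G)\le L+1$. Repeated use of Lemma 7.2, followed by Lemma 7.1, gives:

**(7.2)** *If $S$ is the Sylow $p$-subgroup of some $F_{i+1}(G)/F_i(G)$, then $\operatorname{rk}C_S(A_{p'})$ is bounded.*

Every chief factor $V$ of $\Gamma$ in $G$ is isomorphic to a chief factor within such an $S$. By coprime action, $\dim C_V(A_{p'})$ is bounded. So the rich factors have bounded dimension.

By Clifford's theorem and (M), there is a bounded integer $e\ge1$ such that $G^e=\langle g^e:g\in G\rangle$ induces an abelian group on each rich factor. Thus $(G^e)'\le R(G)$, and $h(G^e)\le k+1$ by (7.1).

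Put $\bar G=G/G^e$. By Lemma 7.2, $\operatorname{rk}C_{\bar G}(A)$ is bounded. So (7.1), (7.2) and the bound on the dimensions of rich factors also hold for $\bar G$.

The exponent of $\bar G$ divides $e$. Hence its prime divisors are bounded, and there are boundedly many non-trivial groups $S$ in (7.2) for $\bar G$. Each $C_S(A_{p'})$ is a $p$-group of bounded rank and exponent. A maximal abelian normal subgroup of it has bounded order and is self-centralizing, so $|C_S(A_{p'})|$ is bounded.

By coprime action, $|C_S(A_{p'})|$ is the product of the numbers $|C_V(A_{p'})|$ over the factors $V$ of a $\bar GA$-chief series of $S$. So only boundedly many of these factors are rich, and each rich one has bounded order. It follows that $|\bar G:R(\bar G)|$ is bounded. The preimage of $R(\bar G)$ in $G$ is normal and has Fitting height at most $2k+1=L$. Hence $|G:F_L(G)|$ is bounded.

For general $G$, apply this case to $F_{L+1}(G)$. It shows that $F(G/F_L(G))$ has bounded order. The Fitting subgroup of a soluble group contains its centralizer, so $G/F_L(G)$ has bounded order too. ∎

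*Proof of Corollary C.* By Hartley's theorem [6], which uses the classification, the soluble radical of $G$ has index bounded in terms of $m$ and $n$. Apply Theorem B to the action of $\langle\varphi\rangle$ on the radical. ∎

*Proof of Corollary D.* The group $G$ is locally finite. Put $L=c\,\ell(A)$. By Theorem B, the indices $|H:F_L(H)|$ are bounded as $H$ runs over the finite subgroups containing $A$. Choose $H_0$ for which this index is largest.

For finite subgroups $H_0\le H\le H_1$ we have $H\cap F_L(H_1)\le F_L(H)$, so
$$|H_1:F_L(H_1)|\ge|H:H\cap F_L(H_1)|\ge|H:F_L(H)|.$$
By the choice of $H_0$, all these indices are equal, and $H\cap F_L(H_1)=F_L(H)$. Hence the union $F$ of the subgroups $F_L(H)$, over finite $H\ge H_0$, is a normal subgroup of finite index in $G$.

For each $i$, take the union of the $i$-th terms of the lower Fitting series of the groups $F_L(H)$. These unions are normal in $G$. They form a series of $F$ of length at most $L$ with locally nilpotent factors. ∎
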